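\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Sc}{\mathrm{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Cone}{\mathscr C}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\DD}{\mathrm D}

\title{Expanding tangent flows of asymptotically conical Ricci flows:\\
self-similarity and strong uniqueness}
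\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a noncollapsed Type~III Ricci flow on an asymptotically conical
manifold converges, after rescaling, to a unique gradient expanding soliton.
No curvature sign, symmetry, or stability is assumed. The same holds at time
zero for flows coming out of an isolated conical singularity, under a volume
bound for the core. With this volume bound, every tangent flow is a gradient
expander even when the initial metric approaches its cone at no prescribed
rate. The proof rests on a finite relative version of the expander entropy and
a \L ojasiewicz--Simon inequality for it.
\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci flow can be rescaled before a singular time, after a singular time, or
at infinite time. In the first case, Perelman's monotonicity formulas
\cite{Per02} lead to shrinking solitons. In the other two, the expected models
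are expanding solitons; see \cite{FIK03,FIN05}. The basic examples are flows
coming out of a conical singularity and immortal flows on manifolds with
conical ends. The expander entropy of Feldman--Ilmanen--Ni \cite{FIN05} is
monotone on closed manifolds, but it diverges in these examples, because the
natural measure of an asymptotically conical (AC) expander grows like
$e^{r^2/4}$. This leaves three questions. Are the rescaled limits solitons? Are
they gradient? Do they depend on the sequence of scales? We study these
questions for noncollapsed flows with curvature bounded by $A/t$.

To our knowledge, earlier affirmative answers all use additional structure.
With nonnegative curvature, the differential Harnack inequality identifies the
limits; see Cao \cite{Cao97} and Schulze--Simon \cite{SS13}. Deruelle
\cite{Der16} constructed expanders from positively curved cones, and
Gianniotis--Schulze \cite{GS18} used their stability to construct flows out of
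conical singularities. Bamler--Chen \cite{BC23} developed a degree theory for
four-dimensional AC gradient expanders. In general one cannot deduce
self-similarity from uniqueness of the flow, since Angenent--Knopf \cite{AK22}
found cones with several expanders. On noncompact manifolds there are also
nongradient expanders \cite{Lot07} and expanding breathers which are not
solitons \cite{Top}.

The closest work on the entropy is that of Deruelle--Schulze \cite{DS23}. They
defined the relative entropy of two gradient expanders with the same cone. For
mean curvature flow, Bernstein--Wang \cite{BW22}, following a proposal of
Ilmanen, proved monotonicity of a relative entropy along flows out of an exact
cone which are trapped between two expanders. Chodosh--Daniels-Holgate--Schulze
\cite{CDS24} used barriers to identify the outermost flows from a conical
singularity.

For uniqueness of limits, the standard tool is Simon's infinite-dimensional
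version \cite{Sim83} of the \L ojasiewicz inequality \cite{Loj65}. It was
applied to compact Ricci shrinkers by Sun--Wang \cite{SW15}, to Ricci-flat ALE
metrics by Deruelle--Ozuche \cite{DO20}, and to AC mean curvature shrinkers by
Chodosh--Schulze \cite{CS21}. Recently Li--Yan--Zhang \cite{LYZ26} proved strong
uniqueness of tangent flows modeled on AC Ricci shrinkers. They make the
entropy analytic by solving for its potential, reduce to finite dimensions in a
global weighted divergence free gauge, and give up a small power to reach the
$L^2$ norm of the soliton defect. They then apply the inequality to a complete
extension of the controlled part of the flow.

We carry this scheme over to expanders. Two new difficulties appear. First,
there is no finite monotone functional to start from, and no soliton is given
in advance. We construct the functional from the flow itself. Second, the
weight now grows, so even a tiny change of the cone has infinite norm. The
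complete extension must therefore be attached to one fixed end. If the initial
metric approaches the cone slowly, the resulting errors are not integrable in
time. In that case we use the inequality to show that the entropy has only
finitely many critical values, and this replaces integrability.

We first state the inequality. Let $(\Sigma,g_\Sigma)$ be a closed, possibly
disconnected, manifold of dimension $n-1\ge1$. Put
\[
 \Cone=(0,\infty)\times\Sigma,\qquad g_C=\dd r^2+r^2g_\Sigma,\qquad
 D_\lambda(r,x)=(\lambda r,x),\qquad X=-\tfrac r2\,\partial_r .
\]
Let $N$ be a connected $n$-manifold containing $\Cone$ as an open subset, such
that $K_\rho=N\setminus\{r>\rho\}$ is a compact domain with boundary
$\{r=\rho\}$ for every $\rho>0$. Any manifold with conical ends has this form
after its end chart is changed on a bounded collar. Write
\[
 \Phi(g,f)=\Ric_g+\nabla^2f+\tfrac12g .
\]
A \emph{gradient expander} is a complete pair with $\Phi=0$. We normalize it by
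$\Sc_g+|\nabla f|^2+f=0$, where $\Sc_g$ is the scalar curvature.

Suppose $(N,g_0,f_0)$ is a gradient expander with $\nabla f_0=X$ and
$|\nabla^j(g_0-g_C)|=O(r^{-2-j})$ for large $r$ and all $j$. Let $H^m$ denote
the Sobolev spaces of the measure $e^{-f_0}\dd V_{g_0}$.
Section~\ref{sec:entropy} assigns to each nearby metric $g$ a potential $f_g$
and a finite relative entropy $\mu(g)$.

\begin{Theorem}\label{thm:LS-intro}
There are $m\in\mathbb N$, $\epsilon,C>0$, and $\vartheta\in(0,\frac12)$ such
that $\|g-g_0\|_{H^m}<\epsilon$ implies
\begin{equation}\label{eq:LS}
 |\mu(g)-\mu(g_0)|^{1-\vartheta}\le
 C\Big(\int_N|\Phi(g,f_g)|_g^2\,e^{-f_g}\dd V_g\Big)^{1/2}.
\end{equation}
\end{Theorem}

This is contained in Theorem~\ref{thm:LS}. The expander may be unstable,
degenerate, and nonintegrable.

We turn to the flows. There are two cases, labeled by the limiting time $t_*$.
\begin{itemize}
\item $t_*=\infty$. The flow $(N,g(t))_{t\ge0}$ is complete, has bounded
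curvature on compact time intervals, and $\lambda^{-2}D_\lambda^*g(0)\to g_C$
in $C^\infty_{\rm loc}(\Cone)$ as $\lambda\to\infty$.
\item $t_*=0$. The flow $(M,g(t))_{0<t\le T}$ is complete, and $M$ contains
$K_{r_0}$ for some $r_0>0$. It extends smoothly to $t=0$ on $\{0<r\le r_0\}$,
and $\lambda^{-2}D_\lambda^*g(0)\to g_C$ in $C^\infty_{\rm loc}(\Cone)$ as
$\lambda\to0$.
\end{itemize}
We always assume that, for $t\ge1$ in the first case and for $0<t\le T$ in the
second,
\begin{equation}\label{eq:typeIII}
 |\Rm_{g(t)}|\le A/t,\qquad \inj_{g(t)}\ge\sqrt t/A .
\end{equation}
Two further conditions will appear. The \emph{volume condition} is
\begin{equation}\label{eq:V}
 \limsup_{t\to t_*}\,t^{-n/2}\Vol_{g(t)}(K_{\rho\sqrt t})<\infty
 \quad\text{for every }\rho>0 .
\end{equation}
The \emph{rate condition} is that, as $\lambda\to t_*$,
\begin{equation}\label{eq:rate}
 \|\lambda^{-2}D_\lambda^*g(0)-g_C\|_{C^2(\{1\le r\le2\})}
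 =O(|\log\lambda|^{-m})\quad\text{for every }m .
\end{equation}
Any power rate of convergence to the cone implies \eqref{eq:rate}.

\begin{Theorem}[Main result]\label{thm:main}
Let $g(t)$ be a flow of either kind satisfying \eqref{eq:typeIII}.
\begin{enumerate}
\item[(i)] Assume \eqref{eq:V}. Every sequence $t_i\to t_*$ has a subsequence
along which $t_i^{-1}g(t_i)$, based at points of $K_{\sqrt{t_i}}$, converges
smoothly to a gradient expander on $N$ asymptotic to $g_C$. The rescaled flows
$t_i^{-1}g(t_i\,\cdot)$ converge to its self-similar flow. All these limits have
the same relative entropy.
\item[(ii)] Assume \eqref{eq:V} and \eqref{eq:rate}. Then the limit $g_\infty$
is unique up to isometry. There are $\gamma>0$ and diffeomorphisms $\Psi_t$ of
$N$ such that, for every compact $K\subset N$ and every $j$,
\[
 \|t^{-1}\Psi_t^*g(t)-g_\infty\|_{C^j(K)}\le C_{j,K}\,|\log t|^{-\gamma}
 \quad\text{as }t\to t_* ,
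\]
and $\Psi_t^{-1}(K_{\sqrt t})$ stays in a fixed compact set.
\item[(iii)] If $t_*=\infty$, then \eqref{eq:rate} implies \eqref{eq:V}.
\end{enumerate}
\end{Theorem}

The three parts are proved in Theorem~\ref{thm:selfsimilar},
Theorem~\ref{thm:unique}, and Lemma~\ref{lem:volume}. A lower scalar curvature
bound also gives \eqref{eq:V}, because $\partial_t\dd V=-\Sc\,\dd V$. For
$t_*=\infty$ it suffices that $\Sc_{g(t)}\ge0$. For $t_*=0$ it suffices that
$\Sc_{g(t)}\ge-C$ and that no volume concentrates at the tip, meaning that
$\Vol_{g(t)}(K_\rho)\to\Vol_{g(0)}(\{0<r\le\rho\})$ as $t\to0$.

The bounds \eqref{eq:typeIII} are hypotheses, and we do not derive them from the
initial metric. We also do not prove uniqueness without \eqref{eq:rate}.
\L ojasiewicz arguments at a finite-time singularity, such as that of
\cite{LYZ26}, give only a fixed power of the logarithm of the scale. This is
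why part~(i) is formulated with no rate.

\begin{Corollary}\label{cor:main}
Let $g$ be a complete metric on $N$ which is asymptotic to $g_C$ at infinity
with the rate \eqref{eq:rate}, and let $g(t)$ be its Ricci flow with bounded
curvature.
\begin{enumerate}
\item[(i)] If the flow is immortal and satisfies \eqref{eq:typeIII}, then
$t^{-1}g(t)$ converges to a unique gradient expander as $t\to\infty$.
\item[(ii)] If $g(T)=\lambda\varphi^*g$ for some $T>0$, $\lambda>1$, and a
diffeomorphism $\varphi$, then a multiple of $g$ is a gradient expander. In
particular, every expanding Ricci soliton with these asymptotics is gradient.
\end{enumerate}
\end{Corollary}

Part~(ii) extends the theorem on the absence of expanding breathers
\cite{Per02} from closed manifolds to AC manifolds.

Here is the idea of the proof. Two Ricci flows with the same conical initial
data differ by almost $e^{-r^2/4}$ at time one. Comparing one such flow with its
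own rescalings shows that its end is a gradient expander up to errors of this
size. We use that end as a reference. The first variation of the entropy pairs
two such errors against the weight $e^{r^2/4}$, so it converges and defines
$\mu$. We then attach the reference end to the rescaled flow at a slowly
growing radius. Along the resulting complete metrics, $\mu$ increases up to a
small error. It can cross a noncritical level in only one direction, and this
forces it to converge. Under \eqref{eq:rate} the error is summable, and
\eqref{eq:LS} gives finite length.

Section~\ref{sec:prelim} contains the exterior estimates and the linear theory.
Section~\ref{sec:entropy} constructs the entropy and proves its analyticity.
The inequality is proved in Section~\ref{sec:LS} and applied to the flow in
Section~\ref{sec:flow}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

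For a pair $(g,f)$ write $\Delta_f=\Delta-\nabla_{\nabla f}$ and
$\dv_fT=\dv T-T(\nabla f,\cdot)$, and set
\[
 Q(g,f)=2\Delta f-|\nabla f|^2+\Sc_g-f+n .
\]
The contracted Bianchi identity gives
\begin{equation}\label{eq:bianchi}
 \dv_f\Phi=\tfrac12\dd Q .
\end{equation}
For a variation $(h,\phi)$ of $(g,f)$, the standard formulas for the curvature
and the Hessian give
\begin{align}
 \DD Q[h,\phi]&=(2\Delta_f-1)(\phi-\tfrac12\tr h)+\dv_f\dv_fh
   -\langle\Phi,h\rangle,\label{eq:DQ}\\
 \DD\Phi[h,\phi]&=-\tfrac12\Delta_fh-\Rm(h)+\mathrm{Sym}\nabla\dv_fh
   +\nabla^2(\phi-\tfrac12\tr h)+\tfrac12(\Phi\circ h+h\circ\Phi).\label{eq:DPhi}
\end{align}
Here $\Rm(h)$ is the curvature term, normalized so that $\Rm(g)=\Ric$. The
shrinking versions of these formulas are in \cite[Section~3]{LYZ26}.

\begin{Definition}
A tensor $T$ on $\{r\ge R\}$ is \emph{rapid} if
$|\nabla^jT|\le C_{j,\theta}\,e^{-\theta r^2/4}$ for all $j\ge0$ and all
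$\theta<1$, with respect to $g_C$. A family is \emph{uniformly rapid} if the
constants are common to its members. We write $T\equiv T'$ when $T-T'$ is rapid.
\end{Definition}

Rapid tensors stay rapid after differentiation, and after multiplication by a
tensor whose derivatives all grow polynomially. If all derivatives of $T$ grow
polynomially, interpolation on unit balls shows that it is enough to check the
case $j=0$.

\subsection{Exterior estimates}

Call a Ricci flow on a region of $\Cone$, defined for $0\le t\le T\le2$,
\emph{controlled} if
\begin{equation}\label{eq:controlled}
 \tfrac12g_C\le g(t)\le2g_C,\qquad |\nabla^jg(t)|\le C_jr^{-j}\quad(j\ge1),
\end{equation}
with respect to $g_C$. The flow equation then gives
$|\nabla^j(g(t)-g(0))|\le C_j'r^{-2-j}$. The next lemma combines Kotschwar's
energy method \cite{Kot14} with the exponential weights familiar from Gaussian
heat kernel bounds.

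\begin{Lemma}\label{lem:compare}
Let $g,\tilde g$ be controlled flows on $\{R\le r\le2L\}\times[0,1]$, with
$L\ge R+1\ge2$. Suppose $g(0)$ and $\tilde g(0)$ are within $e^{-L^2}$ of $g_C$
in $C^2$. Then, for all $j\ge0$ and $\theta<1$,
\[
 |\nabla^j(g(1)-\tilde g(1))|\le C\,e^{-\theta L^2/4}\quad\text{on }\{r=L\}.
\]
The constant depends only on $j,\theta,R$, the cone, and the constants in
\eqref{eq:controlled}.
\end{Lemma}

\begin{proof}
Use the norms and connection of $g(t)$. Put $h=g-\tilde g$,
$B=\nabla-\tilde\nabla$, and $T=\Rm-\widetilde{\Rm}$, with curvatures of type
$(3,1)$, and let $u=|h|^2+|B|^2+|T|^2$. Subtracting the evolution equations, as
in \cite{Kot14}, gives a tensor $U$ such that
\[
 |\partial_th|+|U|+|\partial_tT-\Delta T-\dv U|\le Cu^{1/2},\qquad
 |\partial_tB|\le C(u^{1/2}+|\nabla T|).
\]
Fix $\epsilon\in(0,\frac14)$. There is $R_\epsilon\ge R$ such that
$|\dd r|^2\le1+\epsilon$ on $\{r\ge R_\epsilon\}$ when $L$ is large. For bounded
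$L$ there is nothing to prove. Set
\[
 \varrho=(L-R_\epsilon-1-|r-L|)_+,\qquad W=\psi^2e^{L\varrho}.
\]
Here $\psi(r)$ is a cutoff with bounded gradient, supported in
$(R_\epsilon,2L)$ and equal to one on the support of $\varrho$.

Differentiate $\int uW\dd V$ and integrate $\Delta T$ and $\dv U$ by parts. This
produces the term $-2\int|\nabla T|^2W$. The terms containing $\nabla\psi$ live
where $\varrho=0$ and contribute at most $CL^n$. For the derivative of the
exponential,
\[
 2L|\nabla\varrho|\,|\nabla T|\,|T|
 \le(2-\epsilon)|\nabla T|^2+(\tfrac12+\epsilon)L^2|T|^2,\qquad
 2L|\nabla\varrho|\,|U|\,|T|\le CLu .
\]
The remaining $\epsilon|\nabla T|^2$ absorbs $C(|U|+|B|)|\nabla T|$ at the cost
of $C_\epsilon u$. Hence
\[
 \frac{\dd}{\dd t}\int uW\le
 \big((\tfrac12+\epsilon)L^2+C_\epsilon L\big)\int uW+CL^n .
\]
Initially $\int uW\le CL^ne^{-L^2}$. Apply Gronwall's inequality and use
$W\ge e^{L^2-C_\epsilon L}$ on $\{|r-L|\le1\}$. At time one we obtain
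\[
 \int_{\{|r-L|\le1\}}|h|^2\le C_\epsilon\, e^{-(\frac12-2\epsilon)L^2}.
\]
Interpolation with \eqref{eq:controlled} on unit balls finishes the proof.
\end{proof}

\begin{Definition}
A metric $g_*$ on $\{r\ge R\}$ is a \emph{reference metric} if
$|\nabla^j(g_*-g_C)|\le C_jr^{-2-j}$ for all $j$ and
\begin{equation}\label{eq:ref}
 \Ric_{g_*}+\tfrac12g_*+\tfrac12\Lie_Xg_*\equiv0 .
\end{equation}
\end{Definition}

\begin{Lemma}\label{lem:ref}
If $g^0(t)$ is a controlled flow on $\{r\ge R\}\times[0,2]$ with $g^0(0)=g_C$,
then $g_*=g^0(1)$ is a reference metric.
\end{Lemma}

\begin{proof}
For $1\le\lambda\le2$ and $0\le t\le1$, put
$g^\lambda(t)=\lambda^{-1}D_{\sqrt\lambda}^*g^0(\lambda t)$. These flows are
controlled and start from $g_C$. By Lemma~\ref{lem:compare}, the tensors
$g^\lambda(1)-g_*$ are uniformly rapid. All their derivatives in $\lambda$ and
in space are bounded, by \eqref{eq:controlled} and the flow equation.
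Interpolation in $\lambda$ shows that
$\partial_\lambda g^\lambda(1)|_{\lambda=1}$ is rapid. This derivative is $-2$
times the left side of \eqref{eq:ref}.
\end{proof}

For any metric $g$ with $g\equiv g_*$ and any $\theta\in(0,1)$, direct
computation gives, for large $r$,
\begin{equation}\label{eq:barrier}
 (\Delta-\nabla_X)e^{-\theta r^2/4}\le-c_\theta r^2e^{-\theta r^2/4},\qquad
 (\Delta-\nabla_X)r^{-1}\le-\tfrac14r^{-1}.
\end{equation}

\begin{Lemma}\label{lem:refpot}
For a reference metric put $f_*=-|X|_{g_*}^2-\Sc_{g_*}$. Then
$f_*=-r^2/4+O(1)$, and
\[
 \nabla f_*\equiv X,\qquad \Phi(g_*,f_*)\equiv0,\qquad Q(g_*,f_*)\equiv0 .
\]
\end{Lemma}

\begin{proof}
All operators are those of $g_*$. Let $\xi=X^\flat$ and $\beta=\dd\xi$. Since
$g_C(X,\cdot)$ is closed, $\beta=O(r^{-2})$. Applying $\dv-\frac12\dd\tr$ to
\eqref{eq:ref} gives
\begin{equation}\label{eq:xi}
 \Delta\xi+\Ric(X)\equiv0 .
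\end{equation}
The Hodge Laplacian on one-forms is $\Delta_H=\Delta-\Ric$. So \eqref{eq:xi} and
\eqref{eq:ref} give
\[
 \Delta_H\xi\equiv-2\Ric(X)\equiv\xi+(\Lie_Xg_*)(X,\cdot)=\xi+\Lie_X\xi .
\]
Apply $\dd$, and use $\nabla X=-\frac12\mathrm{Id}+O(r^{-2})$ and
$\Rm=O(r^{-2})$. The zeroth-order terms of order one cancel. Kato's inequality
then gives
\[
 (\Delta-\nabla_X+Cr^{-2})|\beta|\ge-C_\theta e^{-\theta r^2/4}.
\]
By \eqref{eq:barrier}, $r^{-1}$ is a positive supersolution of this operator for
large $r$, and $|\beta|=o(r^{-1})$. The comparison principle gives
$|\beta|\le C_\theta'e^{-\theta r^2/4}+\epsilon r^{-1}$ for every $\epsilon>0$.
Thus $\beta$ is rapid, and \eqref{eq:ref} becomes
$\nabla\xi\equiv-\Ric-\frac12g_*$. It follows that
\[
 \dd|X|^2\equiv-2\Ric(X)-\xi,\qquad
 \dd\Sc=2\dv\Ric\equiv-2\Delta\xi\equiv2\Ric(X).
\]
Adding these gives $\dd f_*\equiv\xi$, and hence $\Phi\equiv0$. The trace of
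this relation is $\Delta f_*\equiv-\Sc-\frac n2$. Substituting it into $Q$ gives
$Q\equiv0$.
\end{proof}

\subsection{Weighted Sobolev spaces}

Fix a reference metric on $\{r\ge R\}$. A smooth metric $g$ on $N$ is
\emph{admissible} if $g\equiv g_*$. A smooth pair $(g,f)$ is admissible if also
$f\equiv f_*$. For such a pair, define $H^j$ on any tensor bundle by
\[
 \|T\|_{H^j}^2=\sum_{i\le j}\int_N|\nabla^iT|^2e^{-f}\dd V_g .
\]
Different admissible pairs give equivalent norms. Smooth compactly supported
tensors are dense. Rapid tensors lie in every $H^j$, since
$e^{-f}\asymp e^{r^2/4}$ on the end.

\begin{Lemma}\label{lem:sobolev}
Let $(g,f)$ be admissible.
\begin{enumerate}
\item[(i)] The map $T\mapsto\nabla f\otimes T$ is bounded from $H^{j+1}$ to
$H^j$. The inclusion $H^{j+1}\subset H^j$ is compact.
\item[(ii)] If $j>i+n/2$, then $H^j$ embeds in the space of $C^i$ tensors whose
derivatives through order $i$ tend to zero at infinity. If $j>n$, products are
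bounded on $H^j$.
\item[(iii)]  For $c>0$, the operator $\Delta_f-c:H^{j+2}\to H^j$ is an
isomorphism.
\item[(iv)] For even $j<m$, one has
$\|T\|_{H^j}\le C\|T\|_{H^0}^{1-j/m}\|T\|_{H^m}^{j/m}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The derivatives of $f$ of order at least two are bounded, and
$|\nabla f|\asymp r$ on the end. Integration by parts gives
\[
 \int|\nabla f|^2|T|^2e^{-f}
 =\int\big(|T|^2\Delta f+2\langle\nabla_{\nabla f}T,T\rangle\big)e^{-f}.
\]
Hence $\||\nabla f|\,T\|_{H^0}\le C\|T\|_{H^1}$. Applying this to the
derivatives of $T$ proves the first claim in~(i). It also makes the tails
uniformly small, so the second claim follows from Rellich's theorem.

The metric has bounded geometry and the weight is bounded below. So the
unweighted Sobolev embedding proves the first claim in~(ii). For the second, in
each term of the Leibniz rule one factor carries at most $j/2$ derivatives and
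is therefore bounded.

For (iii), the commutator has the form
\[
 [\Delta_f,\nabla]T=(\Rm+\nabla^2f)*\nabla T+(\nabla\Rm+\Rm*\nabla f)*T ,
\]
and its coefficients are bounded with all derivatives. Integration by parts
gives $\|T\|_{H^2}\le C(\|\Delta_fT\|_{H^0}+\|T\|_{H^0})$ for compactly
supported $T$. By completeness, $\Delta_f$ is essentially self-adjoint and
nonpositive, so its maximal domain is $H^2$. This is the case $j=0$. The others
follow by induction from the equation for $\nabla T$.

Finally, (iii) identifies the $H^{2i}$ norm with $\|(1-\Delta_f)^iT\|_{H^0}$ up
to constants. The spectral theorem gives~(iv).
\end{proof}

\section{Analyticity of the relative entropy}\label{sec:entropy}

In this section $k$ is any even integer with $k\ge2n+8$.

\subsection{The relative functional}

The density of the expander entropy \cite{FIN05}, at scale one and with a
convenient additive constant, is
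\[
 \ell(g,f)=(\Sc_g+|\nabla f|^2-f+n-1)\,e^{-f}\dd V_g .
\]
If $(g,f)$ equals $(g_*,f_*)$ outside a compact set, define
\[
 \W(g,f)=\int_{K_\rho}\ell(g,f)-\int_{\{R\le r\le\rho\}}\ell(g_*,f_*)
\]
for any sufficiently large $\rho$. For compactly supported variations,
Perelman's computation \cite[Section~1]{Per02} gives
\begin{equation}\label{eq:DW}
 \DD\W[h,\phi]=\int_N\big(-\langle\Phi,h\rangle
   +(\tfrac12\tr h-\phi)\,Q\big)\,e^{-f}\dd V_g .
\end{equation}
Fix one such pair $(g_1,f_1)$. Let $\mathcal U^k$ be the set of pairs
$(g_1+h,f_1+\phi)$ with $h,\phi\in H^k$ and $g_1+h$ positive definite. It is
open and convex, and it contains all admissible pairs.

\begin{Lemma}\label{lem:W}
The maps $\Phi,Q:\mathcal U^k\to H^{k-2}$ are real analytic. The functional $\W$
has a unique continuous extension to $\mathcal U^k$. The extension is real
analytic, satisfies \eqref{eq:DW} for all $h,\phi\in H^k$, and is invariant
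under compactly supported diffeomorphisms.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:refpot}, $\Phi$ and $Q$ are rapid at $(g_1,f_1)$. The
difference $g^{-1}-g_1^{-1}\in H^k$ is analytic in $h$ by
Lemma~\ref{lem:sobolev}(ii). The changes in $\Phi$ and $Q$ are finite sums of
products of this difference, derivatives of $h$ and $\phi$, and background
tensors. The only unbounded background tensor is $\nabla f_1$. In each term, the
number of factors $\nabla f_1$ plus the number of derivatives on $h$ and $\phi$
is at most two. Parts (i) and (ii) of Lemma~\ref{lem:sobolev} prove the first
assertion.

The ratio of $e^{-f}\dd V_g$ to $e^{-f_1}\dd V_{g_1}$ is an analytic map into
the bounded functions. So the right side of \eqref{eq:DW} is an analytic
one-form on $\mathcal U^k$. Its integral along the segment from $(g_1,f_1)$ is
an analytic function. For compactly supported $(h,\phi)$, this function equals
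$\W-\W(g_1,f_1)$. The remaining assertions follow by density.
\end{proof}

\subsection{The potential and its analytic dependence}

Call a family of admissible metrics \emph{uniform} if the following bounds are
common to its members:
\begin{itemize}
\item on $\{r\ge R\}$, the tensors $g-g_*$ are uniformly rapid and
$g\ge cg_C$ for some $c>0$;
\item on $N$, the injectivity radius is bounded below and each $|\nabla^j\Rm|$
is bounded above.
\end{itemize}
The size of $K_R$ is not restricted.

\begin{Proposition}\label{prop:potential}
For each admissible $g$ there is a unique $f_g$ with $Q(g,f_g)=0$ and
$f_g-f_*\to0$ at infinity. The pair $(g,f_g)$ is admissible. Put
\[
 \mu(g)=\W(g,f_g),\qquad\Phi(g)=\Phi(g,f_g).
\]
In a uniform family, $f_g-f_*$ is uniformly rapid, $f_g$ is uniformly bounded on
$K_R$, and
\begin{equation}\label{eq:muvol}
 \mu(g)\le C-c\Vol_g(K_R)
\end{equation}
for uniform constants $C,c>0$.
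\end{Proposition}

\begin{proof}
If $f-f'$ has a positive maximum, then $Q(g,f)-Q(g,f')\le-(f-f')<0$ at that
point. This proves uniqueness.

For existence, let $\bar f$ be $f_*$ multiplied by a cutoff which vanishes on
$K_R$ and equals one on $\{r\ge R+1\}$. Put $\sigma=Q(g,\bar f)$. It is
uniformly rapid and uniformly bounded with all derivatives. With
$f=\bar f-2\log v$, the equation $Q(g,f)=0$ reads
\begin{equation}\label{eq:v}
 4\Delta_{\bar f}v=v\,(\sigma+2\log v).
\end{equation}
Let $b=\sup|\sigma|$. The constants $e^{-b/2}$ and $e^{b/2}$ are a subsolution
and a supersolution. So \eqref{eq:v} has a solution between them on each
$K_\rho$, with boundary value one. It satisfies
\[
 4\Delta_{\bar f}(v-1)-\kappa\,(v-1)=\sigma v,\qquad
 \kappa=\frac{2v\log v}{v-1}>0 .
\]
Since $\nabla\bar f\equiv X$, the first inequality in \eqref{eq:barrier} and the
maximum principle give $|v-1|\le C_\theta e^{-\theta r^2/4}$ on the end,
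independently of $\rho$. Let $\rho\to\infty$. Interior estimates on balls of
radius comparable to $(1+r)^{-1}$ bound the derivatives with only polynomial
losses. This gives $f_g$ and the uniform bounds.

For \eqref{eq:muvol}, interpolate between $(g,f_g)$ and $(g_*,f_*)$ across
$\{R+1\le r\le R+2\}$, and use the reference pair beyond. By \eqref{eq:DW} and
the uniform rapid bounds, this changes $\W$ by a bounded amount. Hence
$\mu(g)=\int_{K_R}\ell(g,f_g)+O(1)$. The equation $Q=0$ gives
$\ell=(2\Delta e^{-f_g}-e^{-f_g})\,\dd V_g$. The first term integrates to a
bounded boundary term, and $f_g$ is bounded on $K_R$.
\end{proof}

\begin{Proposition}\label{prop:analytic}
Let $g_0$ be admissible. The maps $g\mapsto f_g-f_{g_0}\in H^k$,
$g\mapsto\Phi(g)\in H^{k-2}$, and $g\mapsto\mu(g)$ extend real analytically to a
neighborhood of $g_0$ in $g_0+H^k$. There,
\begin{equation}\label{eq:Dmu}
 \DD\mu_g[h]=-\int_N\langle\Phi(g),h\rangle\,e^{-f_g}\dd V_g .
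\end{equation}
The function
\[
 \D(g)^2=\int_N|\Phi(g)|^2e^{-f_g}\dd V_g
\]
is also analytic. At an admissible $g$, every rapid vector field $Y$ on $N$
satisfies
\begin{equation}\label{eq:equiv}
 \DD\mu_g[\Lie_Yg]=0,\qquad \DD(\D^2)_g[\Lie_Yg]=0,\qquad
 \DD f_g[\Lie_Yg]=Y(f_g).
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{eq:DQ}, the derivative of $Q$ in $f$ at $(g_0,f_{g_0})$ is
$2\Delta_f-1$. This is an isomorphism $H^k\to H^{k-2}$. The analytic implicit
function theorem gives a branch of solutions of $Q=0$. By uniqueness, it agrees
with $f_g$ at admissible metrics. Formula \eqref{eq:Dmu} follows from
\eqref{eq:DW}.

For a compactly supported diffeomorphism $\varphi$, uniqueness gives
$f_{\varphi^*g}=\varphi^*f_g$. Thus $\mu$ and $\D$ are invariant under
$\varphi$. This proves \eqref{eq:equiv} for compactly supported $Y$. Both sides
are continuous in $Y\in H^{k+1}$, so the general case follows.
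\end{proof}

\section{\L ojasiewicz--Simon inequality}\label{sec:LS}

Fix an admissible $g_0$ with $\Phi(g_0)=0$, and put $f=f_{g_0}$. Operators and
norms in this section are those of $(g_0,f)$. Fix an even $k\ge2n+8$.

\subsection{The weighted divergence free gauge}

For a small vector field $Y$, let $\varphi_Y(x)=\exp_xY(x)$. The next lemma is a
weighted form of Ebin's slice construction \cite{Ebi70}.

\begin{Lemma}\label{lem:slice}
For every sufficiently small $h\in H^{k+2}$ there is $Y\in H^{k+1}$ such that
$\tilde h=\varphi_Y^*(g_0+h)-g_0$ satisfies
\[
 \dv_f\tilde h=0,\qquad
 \|Y\|_{H^{k+1}}+\|\tilde h\|_{H^k}\le C\|h\|_{H^{k+2}} .
\]
Moreover, $\mu(g_0+\tilde h)=\mu(g_0+h)$ and
$\|\Phi(g_0+\tilde h)\|_{H^{k-2}}\le C\|\Phi(g_0+h)\|_{H^{k-2}}$.
\end{Lemma}

\begin{proof}
For small $Y\in H^{k+1}$, the map $\varphi_Y$ is a diffeomorphism which is
$C^1$-close to the identity. By Lemma~\ref{lem:sobolev}(i)--(ii), the function
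$(1+r)|Y|$ is uniformly small, and hence so is $f\circ\varphi_Y-f$. Therefore
$\varphi_Y$ changes the weighted measure by a bounded factor. In each term of
the chain rule, all factors except one are bounded by
Lemma~\ref{lem:sobolev}(ii). So pullback by $\varphi_Y$ is uniformly bounded on
$H^{k-2}$ and $H^k$.

In uniform local charts, $\varphi_Y^*g_0-g_0$ is a smooth function of
$(x,Y,\nabla Y)$ which vanishes for $Y=0$. The tensor $\varphi_Y^*h$ is a smooth
function of $(x,Y,\nabla Y)$ times $h\circ\varphi_Y$. Taylor's formula for this
composition uses two more derivatives of $h$. Its remainder for an increment $Z$
of $Y$ is at most $C\|h\|_{H^{k+2}}\|Z\|_{H^{k+1}}^2$ in $H^k$. Thus
\[
 (Y,h)\longmapsto\varphi_Y^*(g_0+h)-g_0
\]
is $C^1$ from a neighborhood of zero in $H^{k+1}\times H^{k+2}$ to $H^k$.

Compose this map with $\dv_f:H^k\to H^{k-1}$. Since
$\Ric+\nabla^2f=-\frac12g_0$, the derivative in $Y$ at the origin is
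\[
 PY=\dv_f\Lie_Yg_0=(\Delta_f-\tfrac12)Y+\nabla\dv_fY .
\]
It is injective, because
$-\langle PY,Y\rangle_{H^0}\ge\frac12\|Y\|_{H^0}^2$. To see that it is onto
$H^{k-1}$, take $Z\in H^{k-1}$ and solve
\[
 (2\Delta_f-1)u=\dv_fZ,\qquad(\Delta_f-\tfrac12)Y=Z-\nabla u
\]
for $u\in H^k$ and $Y\in H^{k+1}$. The soliton equation gives
$\dv_f\Delta_f=(\Delta_f-\frac12)\dv_f$ on vector fields. Hence
$(\Delta_f-1)(\dv_fY-u)=0$. So $\dv_fY=u$ and $PY=Z$. The implicit function
theorem now gives $Y$ and the estimate.

The identities $\mu(\varphi_Y^*g)=\mu(g)$ and
$\Phi(\varphi_Y^*g)=\varphi_Y^*\Phi(g)$ hold when $Y$ and $g-g_0$ are smooth and
compactly supported. They extend by density. The last assertion follows from the
bound for pullbacks.
\end{proof}

\subsection{Lyapunov--Schmidt reduction}

\begin{Theorem}\label{thm:LS}
There are $m$, $\epsilon,C>0$, and $\vartheta\in(0,\frac12)$ such that
\[
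 |\mu(g)-\mu(g_0)|^{1-\vartheta}\le C\,\D(g)
 \quad\text{whenever }\|g-g_0\|_{H^m}<\epsilon .
\]
In particular, $\mu(g)=\mu(g_0)$ for every such $g$ with $\Phi(g)=0$.
\end{Theorem}

Theorem~\ref{thm:LS-intro} is the case $g_*=g_0$, in which $f_*=f_0$ on the end.

\begin{proof}
Abbreviate $\mu(g_0+h)$ and $\Phi(g_0+h)$ to $\mu(h)$ and $\Phi(h)$. Let
$\mathscr S=H^k\cap\ker\dv_f$.

\emph{Step 1.}
For $h\in\mathscr S$, equation \eqref{eq:DQ} gives
$\DD f_{g_0}[h]=\frac12\tr h$. Then \eqref{eq:DPhi} gives
\[
 \DD\Phi(0)[h]=Lh:=-\tfrac12\Delta_fh-\Rm(h).
\]
By Lemma~\ref{lem:sobolev}, $L:H^k\to H^{k-2}$ is a compact perturbation of an
isomorphism. Its restriction to the closed subspace $\mathscr S$ therefore has
a finite-dimensional kernel $\mathscr K$ and closed range. Write
$\mathscr S=\mathscr K\oplus\mathscr S'$, and let $\Pi$ be the orthogonal
projection of $H^{k-2}$ onto $L\mathscr S$. The map
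\[
 \xi+\eta\longmapsto\big(\xi,\Pi\Phi(\xi+\eta)\big),\qquad
 \xi\in\mathscr K,\quad\eta\in\mathscr S',
\]
is an analytic local diffeomorphism into $\mathscr K\times L\mathscr S$. Let
$c(\xi)$ be the preimage of $(\xi,0)$. For small $h=\xi+\eta\in\mathscr S$, the
Lipschitz bound for the inverse gives
\begin{equation}\label{eq:normal}
 \|h-c(\xi)\|_{H^k}\le C\|\Phi(h)\|_{H^{k-2}} .
\end{equation}

\emph{Step 2.}
The map $\Phi$ is locally Lipschitz. By \eqref{eq:normal}, its $H^{k-2}$ norm is
at most $C\|\Phi(h)\|_{H^{k-2}}$ along the segment from $c(\xi)$ to $h$. So
\eqref{eq:Dmu} gives
\[
 |\mu(h)-\mu(c(\xi))|\le C\|\Phi(h)\|_{H^{k-2}}^2,\qquad
 |\nabla(\mu\circ c)(\xi)|\le C\|\Phi(h)\|_{H^{k-2}} .
\]
The function $\mu\circ c$ is real analytic on a finite-dimensional space, with a
critical point at zero. The \L ojasiewicz inequality \cite{Loj65} provides
$\vartheta_0\in(0,\frac12]$ such that, near zero,
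\[
 |\mu(c(\xi))-\mu(0)|^{1-\vartheta_0}\le C|\nabla(\mu\circ c)(\xi)| .
\]
Since $2(1-\vartheta_0)\ge1$, these estimates combine to give
\begin{equation}\label{eq:strongLS}
 |\mu(h)-\mu(0)|^{1-\vartheta_0}\le C\|\Phi(h)\|_{H^{k-2}} .
\end{equation}
By Lemma~\ref{lem:slice}, this holds for every small $h\in H^{k+2}$.

\emph{Step 3.}
With $\vartheta_0$ fixed, choose an even $m\ge k+2$ so large that
$a=1-\frac{k-2}{m-2}$ exceeds $1-\vartheta_0$. If $\|h\|_{H^m}$ is small, then
Proposition~\ref{prop:analytic} at order $m$ gives $\|\Phi(h)\|_{H^{m-2}}\le1$.
The measure $e^{-f_g}\dd V_g$ is uniformly equivalent to the background measure.
So Lemma~\ref{lem:sobolev}(iv) gives $\|\Phi(h)\|_{H^{k-2}}\le C\D(g)^a$. Insert
this in \eqref{eq:strongLS}, and define $\vartheta$ by
$1-\vartheta=(1-\vartheta_0)/a$.
\end{proof}

\section{Strong uniqueness of expanding tangent flows}\label{sec:flow}

\subsection{Basic setups}

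Let $g(t)$ be as in Theorem~\ref{thm:main}. Put $s=\log t$. The limit
$|s|\to\infty$ is always taken in the direction of $t_*$, and $|s|$ is always
large. On the cone, define the rescaled flows
\[
 g_s(t)=e^{-s}D_{e^{s/2}}^*\,g(e^st),\qquad0\le t\le2 .
\]
Let $\rho_s=\infty$ if $t_*=\infty$. Let $\rho_s=\frac12r_0e^{-s/2}$ if $t_*=0$,
after decreasing $r_0$ if necessary.

\begin{Lemma}\label{lem:pseudo}
There is $R\ge1$ such that $g_s$ is controlled on
$\{R\le r\le\rho_s\}\times[0,2]$, with constants independent of $s$.
\end{Lemma}

\begin{proof}
We use Perelman's pseudolocality theorem \cite[Theorem~10.3]{Per02}. It provides
$\epsilon,\delta>0$ with the following property. Suppose that a complete flow of
bounded curvature initially has $|\Rm|\le\rho^{-2}$ on $B(x,\rho)$, and that the
volume of this ball is at least $1-\delta$ times the Euclidean value. Then
$|\Rm|\le(\epsilon\rho)^{-2}$ on $B_t(x,\epsilon\rho)$ for
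$t\le(\epsilon\rho)^2$, as long as the flow exists.

The metrics $g_s(0)$ are close to $g_C$ on the stated region and satisfy
\eqref{eq:controlled} there. So the theorem applies with $\rho=c\,r(x)$, for a
small fixed $c$. When $t_*=0$, apply it from a positive time and let that time
tend to zero. For large $R$, we obtain $|\Rm|\le Cr^{-2}$ for $0\le t\le2$. On
smaller balls the metrics stay close to the initial one. The local derivative
estimates with initial bounds \cite[Theorem~14.16]{CCG08} then give
$|\nabla^j\Rm|\le C_jr^{-2-j}$ down to $t=0$. Integrating the evolution of the
metric and its connection gives \eqref{eq:controlled}, after increasing $R$.
\end{proof}

A subsequence of the $g_s$ converges on $\{r\ge R\}\times[0,2]$ to a controlled
flow $g^0$ with $g^0(0)=g_C$. From now on the reference metric is $g_*=g^0(1)$,
as permitted by Lemma~\ref{lem:ref}.

Choose a smooth family of diffeomorphisms $\Xi_s$ of $N$ with
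$\Xi_s=D_{e^{s/2}}$ on $\{r\ge1\}$. For example, take radial maps which are the
identity for small $r$. Set
\[
 G(s)=e^{-s}\,\Xi_s^*g(e^s)\quad\text{on }K_{\rho_s},
\]
where $K_\infty=N$. On $\{r\ge1\}$ this equals $g_s(1)$. There are smooth vector
fields $X_s$ on $N$, equal to $X$ on $\{r\ge1\}$, such that
\begin{equation}\label{eq:rescaled}
 \partial_sG=-2P_s(G),\qquad P_s(g):=\Ric_g+\tfrac12g+\tfrac12\Lie_{X_s}g .
\end{equation}
No bound for $\Xi_s$ or $X_s$ on the core will be needed.

\subsection{Complete extensions and almost monotonicity}

Choose a smooth function $L(s)\to\infty$ with $|L'|\le1$ and $2L+2\le\rho_s$,
such that
\begin{equation}\label{eq:L}
 \|g_s(0)-g_C\|_{C^2(\{R\le r\le2L+2\})}\le e^{-(L+1)^2}.
\end{equation}
This is possible because $g_s(0)\to g_C$ on every fixed annulus. Put
$\omega(s)=e^{-L(s)^2/10}$.

If \eqref{eq:rate} holds, then for every $B$ the function
$L=(B\log|s|)^{1/2}$ meets these requirements for large $|s|$. By a diagonal
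choice we may then assume
\begin{equation}\label{eq:omega}
 \omega(s)=O(|s|^{-m})\quad\text{for every }m .
\end{equation}

Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to one on $(-\infty,0]$ and to zero
on $[1,\infty)$. Define a complete metric on $N$ by
\[
 \hat g(s)=G(s)\ \text{ on }K_{L(s)},\qquad
 \hat g(s)=g_*+\chi(r-L(s))\,(G(s)-g_*)\ \text{ on }\{r\ge L(s)\}.
\]
Write
\[
 \hat f=f_{\hat g(s)},\qquad\hat\Phi=\Phi(\hat g(s)),\qquad
 E(s)=\mu(\hat g(s)),\qquad\D(s)=\D(\hat g(s)).
\]
Norms at time $s$ are those of the pair $(\hat g,\hat f)$.

\begin{Proposition}\label{prop:mono}
The metrics $\hat g(s)$ form a uniform family. They satisfy
\begin{equation}\label{eq:hatflow}
 \partial_s\hat g=-2\hat\Phi-\Lie_{Y_s}\hat g+\mathcal E,\qquad
 \|\mathcal E\|_{H^j}\le C_j\,\omega(s),
\end{equation}
where $Y_s=X_s-\nabla\hat f$ is rapid. Moreover,
\begin{equation}\label{eq:mono}
 E'(s)\ge\D(s)^2-C\omega(s)^2 .
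\end{equation}
\end{Proposition}

\begin{proof}
Apply Lemma~\ref{lem:compare} to $g_s$ and $g^0$ at each radius up to $L(s)+1$,
using \eqref{eq:L}. It shows that $G(s)-g_*$ satisfies uniform rapid bounds on
$\{R\le r\le L(s)+1\}$. So $\hat g-g_*$ is uniformly rapid. On the core,
\eqref{eq:typeIII} and Shi's derivative estimates give the remaining bounds for
a uniform family.

Put $\mathcal E=\partial_s\hat g+2P_s(\hat g)$. It vanishes on $K_{L(s)}$ by
\eqref{eq:rescaled}. On the end, \eqref{eq:ref} shows that $P_s(\hat g)$ is
uniformly rapid, and that $P_s(G)$ is uniformly rapid up to radius $L(s)+1$. For
$r\ge L(s)$,
\[
 \partial_s\hat g=-2\chi P_s(G)-L'\chi'\,(G-g_*).
\]
Hence $\mathcal E$ is uniformly rapid and supported in $\{r\ge L(s)\}$. By
Proposition~\ref{prop:potential}, $e^{-\hat f}\le Ce^{r^2/4}$ there. Taking
$\theta$ close to one gives
\[
 \|\mathcal E\|_{H^j}^2\le C\int_L^\infty e^{(1-2\theta)r^2/4}\,r^{n-1}\dd r
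 \le Ce^{-L^2/5}.
\]
Next, $2P_s(\hat g)=2\hat\Phi+\Lie_{Y_s}\hat g$, and $Y_s$ is rapid by
Lemma~\ref{lem:refpot} and Proposition~\ref{prop:potential}. This proves
\eqref{eq:hatflow}.

Locally in $s$, the metric $\hat g$ varies only on a compact set. So it is a
smooth curve in every $H^j$. By \eqref{eq:Dmu} and \eqref{eq:equiv},
\[
 E'=2\D^2-\langle\hat\Phi,\mathcal E\rangle_{H^0}
 \ge\D^2-\tfrac14\|\mathcal E\|_{H^0}^2 . \qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:volume}
If $t_*=\infty$ and \eqref{eq:rate} holds, then \eqref{eq:V} holds.
\end{Lemma}

\begin{proof}
By \eqref{eq:omega} and \eqref{eq:mono}, $E(s)$ is bounded below as
$s\to+\infty$. Then \eqref{eq:muvol} bounds $\Vol_{G(s)}(K_R)$.
Lemma~\ref{lem:pseudo} bounds the volume of each fixed annulus outside $K_R$.
\end{proof}

\subsection{Self-similarity of the limits}

From now on assume \eqref{eq:V}.

\begin{Lemma}\label{lem:compact}
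Let $g_i$ be a uniform sequence of admissible metrics with $\Vol_{g_i}(K_R)$
bounded. After passing to a subsequence, there are diffeomorphisms $\varphi_i$
of $N$, equal to the identity on $\{r\ge R+1\}$, and an admissible metric
$g_\infty$ such that $\varphi_i^*g_i-g_\infty\to0$ in every $H^j$.
\end{Lemma}

\begin{proof}
The set $K_R$ is connected. The volume bound and the bounded geometry therefore
bound its diameter. Take a smooth Cheeger--Gromov limit $N_\infty$ based at a
point of the end, with comparison maps $\Theta_i$ into $N$.

On $\{r>R\}$ the metrics $g_i$ subconverge smoothly in the given chart. So the
maps $\Theta_i^{-1}$ subconverge there to an embedding $\iota$ of this end into
$N_\infty$. By the diameter bound, the complement of its image is compact. Since
$\Theta_i\circ\iota$ tends to the identity, a small isotopy on a collar makes it
equal to the identity on $\{r\ge R+1\}$. The modified maps are diffeomorphisms
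$N_\infty\to N$. Use one of them to identify $N_\infty$ with $N$.

Local smooth convergence and the uniform rapid bounds give admissibility of the
limit and convergence in $H^j$.
\end{proof}

Let $\Omega$ be the set of all limits obtained in this way from sequences
$\hat g(s_i)$ with $|s_i|\to\infty$. Since $L(s)\to\infty$, these are precisely
the pointed limits in Theorem~\ref{thm:main}(i), up to isometry. The functions
$\mu$ and $\D$ are unchanged by the maps $\varphi_i$ and continuous under this
convergence.

\begin{Lemma}\label{lem:uniformbounds}
For every $a<1$ and every even $j\ge2n+8$, the following hold uniformly for
large $|s|$:
\[
 \|\hat\Phi\|_{H^j}\le C\D(s)^a,\qquad
 \|\DD f_{\hat g(s)}\|_{H^j\to H^j}\le C,\qquad
 \Big|\frac{\dd}{\dd s}\D(s)^2\Big|\le C .
\]
The constants in the embeddings of Lemma~\ref{lem:sobolev}(ii) are also uniform.
\end{Lemma}

\begin{proof}
Each statement is invariant under compactly supported diffeomorphisms. By
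Lemma~\ref{lem:compact}, it suffices to check it along a sequence converging to
some $g_\infty\in\Omega$. There the norms are uniformly equivalent to those of
$g_\infty$, and Proposition~\ref{prop:analytic} applies at every order. The
first bound follows from Lemma~\ref{lem:sobolev}(iv), with $m$ large. The second
follows from analyticity. For the third, \eqref{eq:equiv} and \eqref{eq:hatflow}
give $\frac{\dd}{\dd s}\D^2=\DD(\D^2)[-2\hat\Phi+\mathcal E]$, which is bounded.
\end{proof}

The next proof uses a device from the theory of asymptotically autonomous
gradient systems; see \cite[Section~6]{Ben99}.

\begin{Theorem}\label{thm:selfsimilar}
As $|s|\to\infty$, the entropy $E(s)$ converges to a number $E_\infty$, and
$\D(s)\to0$. Every $g_\infty\in\Omega$ is a gradient expander with
$\mu(g_\infty)=E_\infty$. Thus Theorem~\ref{thm:main}(i) holds.
\end{Theorem}

\begin{proof}
We first show that the set
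\[
 \mathcal V=\{\mu(g):g\in\Omega,\ \Phi(g)=0\}
\]
is finite. Otherwise there are expanders $g_i\in\Omega$ with distinct entropies.
They satisfy the hypotheses of Lemma~\ref{lem:compact}, with $R+1$ in place of
$R$. After applying diffeomorphisms, a subsequence converges in every $H^j$ to
an admissible expander. By Theorem~\ref{thm:LS}, its entropies are eventually
constant. This is a contradiction.

By Lemma~\ref{lem:compact}, $E$ is bounded. Suppose $\liminf E<\limsup E$, and
choose $c\notin\mathcal V$ strictly between these numbers. Then $E$ passes from
above $c$ to below $c$, as $s$ increases, at arbitrarily large values of $|s|$.
So there are $s_i$ with
\[
 |s_i|\to\infty,\qquad E(s_i)=c,\qquad E'(s_i)\le0 .
\]
By \eqref{eq:mono}, $\D(s_i)^2\le C\omega(s_i)^2\to0$. A subsequential limit of
$\hat g(s_i)$ is then an expander in $\Omega$ with entropy $c$. This contradicts
$c\notin\mathcal V$. Hence $E$ converges.

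Integrating \eqref{eq:mono} now gives $\int_s^{s+1}\D^2\to0$. Since $\D^2$ is
uniformly Lipschitz by Lemma~\ref{lem:uniformbounds}, $\D(s)\to0$. So every
$g_\infty\in\Omega$ satisfies $\Phi(g_\infty)=0$ and $\mu(g_\infty)=E_\infty$.
It is asymptotic to $g_C$ because it is admissible.

Finally, by \eqref{eq:typeIII} and Hamilton's compactness theorem \cite{Ham95},
the flows $t_i^{-1}g(t_i\,\cdot)$ subconverge to a complete flow $g'(t)$, $t>0$.
Each slice $t^{-1}g'(t)$ is isometric to an element of $\Omega$. Complete flows
of bounded curvature are determined by their initial metric \cite{CZ06}. So $g'$
is the self-similar flow of an expander from each positive time onward.
\end{proof}

\subsection{Finite length and convergence in a fixed gauge}

Assume now also \eqref{eq:rate}, so that \eqref{eq:omega} holds. Put $\tau=|s|$,
and regard $E$, $\D$, and $\omega$ as functions of $\tau$.

\begin{Proposition}\label{prop:length}
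There are $a\in(0,1)$ and $\gamma>0$ such that
$\int_\tau^\infty(\D^a+\omega)\le C\tau^{-\gamma}$.
\end{Proposition}

\begin{proof}
There are $\vartheta\in(0,\frac12)$ and $C$ such that, for large $\tau$,
\begin{equation}\label{eq:LSflow}
 |E-E_\infty|^{1-\vartheta}\le C\D .
\end{equation}
Otherwise $|E-E_\infty|^{1-1/i}>i\,\D$ along a sequence $\tau_i\to\infty$. A
subsequence converges to some $g_\infty\in\Omega$ as in
Lemma~\ref{lem:compact}, and this contradicts Theorem~\ref{thm:LS} at
$g_\infty$.

Put $F=E_\infty-E$ if $t_*=\infty$, and $F=E-E_\infty$ if $t_*=0$. In both cases
\eqref{eq:mono} reads $\dd F/\dd\tau\le-\D^2+C\omega^2$. Fix $m\ge2$ with
$m(1-2\vartheta)\ge1$, and set $\tilde F=F+\tau^{-m}$. By \eqref{eq:omega}, for
large $\tau$,
\begin{equation}\label{eq:Ftilde}
 \frac{\dd\tilde F}{\dd\tau}\le-\D^2-\tau^{-m-1}.
\end{equation}
Since $\tilde F\to0$, it follows that $\tilde F>0$. By \eqref{eq:LSflow} and the
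choice of $m$,
\[
 \tilde F^{2(1-\vartheta)}\le C(\D^2+\tau^{-m-1})
 \le-C\,\frac{\dd\tilde F}{\dd\tau}.
\]
Integration gives $\tilde F\le C\tau^{-1/(1-2\vartheta)}$. So
\eqref{eq:Ftilde} and H\"older's inequality give
\[
 \int_\tau^{2\tau}\D^a\le\tau^{1-a/2}\Big(\int_\tau^{2\tau}\D^2\Big)^{a/2}
 \le C\tau^{-\gamma},\qquad
 \gamma=\frac{a(1-\vartheta)}{1-2\vartheta}-1 .
\]
For $a$ close to one, $\gamma$ is positive. Sum over dyadic intervals and use
\eqref{eq:omega}.
\end{proof}

\begin{Theorem}\label{thm:unique}
The conclusions of Theorem~\ref{thm:main}(ii) hold with this $\gamma$.
\end{Theorem}

\begin{proof}
The fields $Y_s$ are smooth in $(s,x)$ and bounded on compact $s$-intervals. So
they generate diffeomorphisms $\psi_s$ of $N$ with
$\partial_s\psi_s=Y_s\circ\psi_s$, equal to the identity at a fixed time $s_0$.
Put $\tilde g=\psi_s^*\hat g$ and $\tilde f=\psi_s^*\hat f$. By
\eqref{eq:hatflow} and \eqref{eq:equiv},
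\[
 \partial_s\tilde g=\psi_s^*(-2\hat\Phi+\mathcal E),\qquad
 \partial_s\tilde f=\psi_s^*\big(\DD f_{\hat g}[-2\hat\Phi+\mathcal E]\big).
\]
Lemma~\ref{lem:uniformbounds} and the Sobolev embedding give, for every $j$ and
with respect to $\tilde g(s)$,
\[
 \sup_N\big(|\nabla^j\partial_s\tilde g|+|\nabla^j\partial_s\tilde f|\big)
 \le C_j(\D^a+\omega).
\]
The right side is integrable by Proposition~\ref{prop:length}. The case $j=0$
shows that the metrics $\tilde g(s)$ are uniformly equivalent and converge to a
complete metric $g_\infty$. It also shows that $\tilde f(s)$ converges uniformly
to a function $f_\infty$.

The variation of the connection is linear in $\nabla\partial_s\tilde g$. By
induction on the order and Gronwall's inequality, the same bounds therefore hold
on compact sets for a fixed connection. Integrating them gives
\[
 \|\tilde g(s)-g_\infty\|_{C^j(K)}+\|\tilde f(s)-f_\infty\|_{C^j(K)}
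 \le C_{j,K}|s|^{-\gamma}.
\]
Since $\D\to0$, the pair $(g_\infty,f_\infty)$ is a gradient expander.

It remains to locate the core. By Proposition~\ref{prop:potential},
$\hat f=-r^2/4+O(1)$ on the end and $\hat f=O(1)$ on $K_R$, uniformly in $s$.
Also $\hat f\circ\psi_s-\hat f(s_0)$ is uniformly bounded. Hence $\psi_s$ and
$\psi_s^{-1}$ map each compact set into a compact set independent of $s$. In
particular, $\hat g(s)=G(s)$ on $\psi_s(K)$ for large $|s|$. The maps
$\Psi_t=\Xi_s\circ\psi_s$, with $s=\log t$, have the required properties. Every
pointed limit based in $K_{\sqrt t}$ is therefore isometric to $g_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (i) follows from parts (ii) and (iii) of Theorem~\ref{thm:main}.

For part (ii), continue the flow by scaling. Put
$T_j=T(\lambda^j-1)/(\lambda-1)$ and
\[
 g(T_j+\lambda^jt)=\lambda^j(\varphi^j)^*g(t),\qquad0\le t\le T .
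\]
On $[0,T]$ the curvature is bounded, and the injectivity radius is bounded
below. So the continued flow satisfies \eqref{eq:typeIII}. By part~(i), the
metrics $G(\log T_j)$ converge to a gradient expander $g_\infty$.

These metrics are isometric to $\lambda^jT_j^{-1}g$, and
$\lambda^jT_j^{-1}\to(\lambda-1)/T$. If $g$ is flat, its Euclidean volume growth
makes it isometric to $\mathbb R^n$, the Gaussian expander. Otherwise fix a
point where $\Rm_g\ne0$. The corresponding points for $G(\log T_j)$ have
curvature bounded away from zero. By Lemma~\ref{lem:pseudo}, they stay in a
fixed $K_\rho$. Hence $g_\infty$ is isometric to $(\lambda-1)T^{-1}g$.

The self-similar flow of an expanding soliton satisfies the hypothesis of
part~(ii), which gives the last assertion.
\end{proof}

\end{document}
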